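\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ff}{\mathfrak{f}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[LG degenerations and the toric minimal model program]{Degenerations of Landau-Ginzburg models are mirror to the toric minimal model program}
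\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53D37; Secondary 14F08, 14M25, 14E30}

\begin{abstract}
A run of the minimal model program with scaling decomposes the derived category of a projective toric stack. It also determines a degeneration of the mirror potential, which sorts the critical values by size and so decomposes the Fukaya-Seidel category. We prove the conjecture of Diemer, Katzarkov and Kerr that homological mirror symmetry identifies the two decompositions, together with its extension to stacks that are not nef Fano. There is no restriction on the dimension, on the steps of the program or on their centers. The geometric input is an explicit family of Lagrangian spheres, which continues the positive real locus of a fiber across a sector whose angle records the width of a grade restriction window.
\end{abstract}

\maketitle

\section{Introduction}

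A birational map that lowers the canonical class is expected to split a semi-orthogonal piece off the derived category. Bondal and Orlov established this for standard flips \cite{BO}, and Kawamata carried it through the whole toric minimal model program \cite{Kaw}. Each toric step is a variation of GIT quotient. The smaller category sits in the larger one as a \emph{window}, the span of the line bundles whose degrees lie in an interval of prescribed length \cite{HHP,BFK,HL}. The mirror of a toric variety is a Laurent polynomial $W$, or Landau-Ginzburg (LG) model. Its Fukaya-Seidel category \cite{Sei} has semi-orthogonal decompositions of a quite different origin, obtained by dividing the critical values into groups and joining each group to a base point.

Diemer, Katzarkov and Kerr proposed a dictionary between the two constructions \cite{DKK}. They showed that the runs of the minimal model program with scaling on nef Fano toric stacks correspond to the maximal degenerations of $W$. Near such a degeneration the critical values gather in clusters on concentric circles, with one circle for each step of the program. After checking that the ranks of the pieces agree, they conjectured that a single mirror equivalence identifies the two decompositions \cite[Conjecture 3.22]{DKK}. With Ballard and Favero, they then extended the conjecture to all projective toric stacks \cite[Conjecture 1]{BDFKK}. In that setting the outer circles have to be discarded, as had been observed for Hirzebruch surfaces in \cite{AKO}.

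In this paper we prove both conjectures. The following is a shortened form of Theorem~\ref{thm:main} and Corollary~\ref{cor:conj}. All categories are $\C$-linear, and $X$ has trivial generic stabilizer.

\begin{thm}\label{thm:intro}
Let $X$ be a smooth projective toric Deligne-Mumford stack, and let
\[ X=X_j\dashrightarrow X_{j-1}\dashrightarrow\cdots\dashrightarrow X_1\longrightarrow B_1 \]
be the minimal model program with scaling of a generic ample class. Let $B_i$ be the center of the step leaving $X_i$. Let $\cF_i$ be the Fukaya-Seidel category of the degenerating mirror potential over a disc containing the first $i$ circles of critical values. Sufficiently close to the limit, there are equivalences
\[ \cF_i\cong D^b(X_i),\qquad 1\le i\le j, \]
which turn the inclusions $\cF_{i-1}\to\cF_i$ into the window embeddings. They take the clusters on the $i$-th circle to the copies of $D^b(B_i)$ which complement the window.
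\end{thm}

The conjectures were previously known in special cases. Kerr treated weighted blow-ups of toric surfaces \cite{Ke1}, and one run on a non-nef surface is worked out in \cite{BDFKK}. When a step has a zero dimensional center, Kerr proved that the two corresponding pieces are abstractly equivalent \cite{Ke2}. This leaves open both the other centers and the way in which the pieces are glued. Iritani matched the decompositions in $K$-theory for weighted blow-ups of weak Fano toric stacks \cite{Ir2}.

Toric mirror symmetry itself is well established. It has been proved with Lagrangian sections \cite{Ab,HH,BHH} and with sheaves on a skeleton \cite{FLTZ,Kuw,GPS2,GS,Z1}, and for Fano varieties it has been applied to thimbles in \cite{FZ,Wue}. In these models blow-downs and flips appear as changes of the skeleton \cite{HH,Z2}. What has been missing is a way to tell which of the resulting subcategories contains the thimble of a given critical point.

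We answer this by following a single vanishing cycle. If $W$ has positive coefficients, then the positive real locus is a thimble mirror to $\cO$, and rotating the coefficients produces thimbles mirror to all other line bundles. This idea is due to Iritani in $K$-theory \cite{Ir1} and to Hanlon in Floer theory \cite{Han}. To recognize a window, one must know how far the path of the positive thimble can be dragged across a circle of critical values without changing the object.

A step of the program is governed by a linear relation among the rays. Let $\eta_+$ and $-\eta_-$ be the sums of its positive and of its negative coefficients. The circle then carries $d=\eta_+-\eta_-$ equally spaced clusters, and the window has width $\eta_-$. Theorem~\ref{thm:spheres} may be summarized as follows.

\begin{thm}\label{thm:introspheres}
Suppose that $W$ has positive coefficients and $\eta_->0$. Near the circle, the positive real spheres in the fibers of $W$ extend to a family of exact Lagrangian spheres which avoids every critical point and is defined over any prescribed closed subsector of $|\arg w|<\pi\eta_-/d$.
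\end{thm}

The sector lies in the universal cover of $\C^*$ and may wind many times around the origin. It contains exactly $\eta_-$ of the gaps between clusters, so it recovers the width of the window. The same width governs the convergence of Mellin-Barnes integrals \cite{BH} and the grade restriction rule of \cite{HHP}, and the theorem may be read as a Lagrangian form of that rule. Our proof splits $W$ into two groups of monomials and turns them through the angles of a triangle. No holomorphic polygon has to be counted, and the vanishing cycles inside a cluster never have to be identified.

Section~\ref{sec:spheres} constructs the spheres, and Section~\ref{sec:hms} deduces the conjectures. Appendix~\ref{app:est} contains the elementary estimates. Appendix~\ref{app:hms} derives from the literature the precise form of toric mirror symmetry that we use.

\section{Vanishing cycles near a circuit}\label{sec:spheres}

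We begin by locating the critical values of a degenerating potential. We then construct the spheres of Theorem~\ref{thm:introspheres} and look at them in an example.

\subsection{Degenerating potentials}

Let $N$ be a lattice of rank $n$ with dual $M$. Let $A\subset N\setminus\{0\}$ be a finite set whose convex hull contains $0$ in its interior. We regard $M_\C$ as a subspace of $\C^A$ by writing $y_a=\langle a,y\rangle$. Fix $h\in\R^A$, and for $y\in M_\R$ put
\[ \ell(y)=\max_{a\in A}\,(y_a-h_a),\qquad A(y)=\{a\in A: y_a-h_a=\ell(y)\}. \]
Suppose that $A(y)$ is affinely independent but linearly dependent. The linear relations among its elements are then generated by a unique primitive $c\in\Z^A$ with $d=\sum c_a>0$. We call $c$ a \emph{circuit} of $h$, since its support together with the origin is a circuit in the sense of \cite{DKK}. The number $\ell(y)=-\sum c_ah_a/d$ is its \emph{level}.

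\begin{defn}
The vector $h$ is \emph{generic} if every $A(y)$ is affinely independent and distinct circuits of $h$ have distinct levels.
\end{defn}

This holds away from finitely many hyperplanes. It also holds under the transversality condition by which \cite[Section 3.1]{DKK} attaches a maximal degeneration to $h$. Indeed, give $A\cup\{0\}$ the heights $h$ on $A$ and $-s$ at the origin. The cells of the resulting subdivision are the sets on which $\max(\ell(y),s)$ is attained. Transversality says that, for every $s$, this subdivision is a triangulation or involves a single circuit.

We assume from now on that $h$ is generic. Let $s_1<\cdots<s_r$ be the levels, and put $s_{r+1}=\infty$. When the $j$-th circuit $c$ is under discussion we write
\[ C^\pm=\{a:\pm c_a>0\},\qquad \eta_\pm=\sum_{a\in C^\pm}|c_a|,\qquad \deg f=\sum_a c_af_a\quad (f\in\C^A), \]
so that $d=\eta_+-\eta_-$. A point $y$ minimizes $\ell$ exactly when $0$ lies in the convex hull of $A(y)$. Hence $s_1=\min\ell$, and $\eta_-=0$ if and only if $j=1$.

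Let $\TT=M_\R/2\pi M$, and let $Y\cong(\C^*)^n$ be the torus with logarithmic coordinates $x+i\theta$, where $x\in M_\R$ and $\theta\in\TT$. For $\tau>0$ and $\delta\in\R^A$ put
\[ p_a=e^{x_a-\tau h_a},\qquad w_a=p_ae^{i(\theta_a+\delta_a)},\qquad W=\sum_a w_a,\qquad \varphi=\sum_a p_a . \]
The Laurent polynomial $W$ is the regeneration of \cite{DKK}, with parameter $e^{-\tau}$ and with arbitrary phases $\delta$. Asymptotic notation refers to $\tau\to\infty$, and is uniform in $\delta$ and in the points of the region considered. Two positive quantities are \emph{comparable} if each is $O$ of the other.

We use the exhausting K\"ahler potential $\varphi$, whose Liouville form is $\lambda=\sum p_a\,d\theta_a$. The metric on the tangent space $M_\C$ is the restriction of the Hermitian product
\[ (f,g)=\sum_a p_af_a\bar g_a \]
on $\C^A$. We write $\|f\|$ for the corresponding norm, $|f|_\infty$ for $\max|f_a|$, and $\Pi:\C^A\to M_\C$ for the orthogonal projection. Note that $\Pi$ depends on $x$.

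The next lemma makes the circles of \cite[Theorem 3.9]{DKK} explicit. For the $j$-th circuit and $m\in\Z$ put
\[ \rho=d\,e^{\tau s_j}\prod_{c_a\neq0}|c_a|^{-c_a/d},\qquad \psi_m=\frac{\deg\delta+\pi\eta_-+2\pi m}{d}. \]

\begin{lem}\label{lem:crit}
For large $\tau$, at every critical point of $W$ there are $j$ and $m$ such that $\varphi$ is comparable to $\rho$ and $W=\rho e^{i\psi_m}(1+o(1))$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:dom}, the monomials outside some $A(y)$ have total size $o(\varphi)$. At a critical point $\sum w_aa=0$, so the vector $(w_a)$ is within $o(\varphi)$ of a linear relation among the elements of $A(y)$. Thus $A(y)$ supports a circuit $c$, and $w_a=\sigma c_a+o(\varphi)$ for some $\sigma\in\C$ with $|\sigma|$ comparable to $\varphi$. It follows that $W=d\sigma(1+o(1))$ and
\[ e^{\tau ds_j+i\deg\delta}=\prod_a w_a^{c_a}=(-1)^{\eta_-}\sigma^d(1+o(1))\prod_{c_a\ne0}|c_a|^{c_a}. \qedhere \]
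\end{proof}

\subsection{Continuation of the positive sphere}

In this subsection $\delta=0$. On the positive real locus $\{\theta=0\}$ the potential equals the strictly convex function $\varphi$. Its minimum is a nondegenerate critical point of $W$, and $\{\theta=0\}$ is the thimble of this point along the positive real axis. We call it the \emph{positive thimble}. Its level sets are the \emph{positive spheres}.

Fix $j\ge2$ and a number $\psi_*$ with $0<\psi_*<\pi\eta_-/d$.

\begin{thm}\label{thm:spheres}
For large $\tau$ there is a smooth family of exact Lagrangian spheres
\[ S(R,\psi)\subset W^{-1}(Re^{i\psi}),\qquad \rho/2\le R\le2\rho,\quad |\psi|\le\psi_*, \]
such that $S(R,0)$ is the positive sphere. The spheres contain no critical point of $W$, and $\varphi$ is comparable to $\rho$ on them.
\end{thm}

We will rotate the monomials in $C^-$ in one direction and all the others in the opposite direction. The following lemma supplies the two angles. It is the only place where the bound on $\psi_*$ is used.

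\begin{lem}\label{lem:angles}
There are smooth real functions $\alpha,\beta$ of $(t,\psi)\in[0,1]\times[-\psi_*,\psi_*]$, vanishing at $\psi=0$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\eta_+\alpha+\eta_-\beta=d\psi$.
\item $b=(1-t)e^{-i\alpha}+te^{i\beta}$ is real and positive.
\item $q=\eta_-(1-t)e^{-i\alpha}+\eta_+te^{i\beta}$ has positive real part.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry we may take $\psi\ge0$. We look for a solution on the segment given by (i) and $\alpha,\beta\ge0$. On this segment
\begin{equation}\label{eq:bound}
\eta_+\alpha<\eta_-(\pi-\beta),
\end{equation}
and in particular $\alpha+\beta<\pi$. The function $\Im b$ is nonnegative at the end $\alpha=0$ and nonpositive at the end $\beta=0$, so it has a zero. At any zero $b>0$, because $\alpha+\beta<\pi$.

The derivative of $\Im b$ in the direction $(\eta_-,-\eta_+)$ is $-\Re q$. It therefore suffices to prove (iii) at every zero, for then the zero is unique and the implicit function theorem makes it smooth.

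If $\psi=0$ or $t\in\{0,1\}$, then $q$ is a positive real number at a zero. Otherwise $\alpha,\beta>0$ and $(1-t)\sin\alpha=t\sin\beta$, so $\Re q$ is a positive multiple of $\eta_-\cot\alpha+\eta_+\cot\beta$. When $\beta\le\pi/2$, this is at least $\eta_-(\cot\alpha+\cot\beta)>0$. When $\beta>\pi/2$, convexity of the tangent and \eqref{eq:bound} give
\[ \frac{\tan(\pi-\beta)}{\tan\alpha}>\frac{\pi-\beta}{\alpha}>\frac{\eta_+}{\eta_-}, \]
which is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Put $\varphi_-=\sum_{a\in C^-}p_a$ and $\varphi_+=\varphi-\varphi_-$, and evaluate the functions of Lemma~\ref{lem:angles} at $t=\varphi_-/\varphi$. Define $f(x)\in\R^A$ and $\nu\in\R^A$ by
\[ (f_a,\nu_a)=\begin{cases}(\psi-\alpha,\ \eta_-)&\text{if }a\notin C^-,\\ (\psi+\beta,\ \eta_+)&\text{if }a\in C^-.\end{cases} \]
Then $\deg f=\deg\nu=0$, and
\[ \sum_a p_ae^{if_a}=e^{i\psi}P,\qquad\text{where}\quad P=\varphi b=\varphi_+e^{-i\alpha}+\varphi_-e^{i\beta}. \]
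The function $P$ is positive and comparable to $\varphi$. We work in the region $K^{-1}\rho<\varphi<K\rho$, where the constant $K$ is so large that the region contains $\{\rho/4\le P\le4\rho\}$. There Lemma~\ref{lem:proj} gives
\begin{equation}\label{eq:proj}
\|g-\Pi g\|=o(\sqrt\varphi)\,|g|_\infty\qquad\text{whenever }\deg g=0 .
\end{equation}

\emph{Step 1: the level sets $\{P=R\}\subset M_\R$ are spheres.} By \eqref{eq:proj}, the derivative of $\varphi_\pm$ along the vector $\Pi\nu$ is $\eta_\mp\varphi_\pm+o(\varphi)$. As a function of $(\varphi_+,\varphi_-)$, $P$ is homogeneous of degree one and so has bounded first derivatives. Differentiate it along the field $\eta_-\varphi_+\partial_{\varphi_+}+\eta_+\varphi_-\partial_{\varphi_-}$. By Lemma~\ref{lem:angles}(i), the derivative of $(\alpha,\beta)$ is $\sigma(\eta_-,-\eta_+)$ for some real $\sigma$. Therefore
\[ dP(\Pi\nu)=(1-i\sigma)\,q\varphi+o(\varphi). \]
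Since $|1-i\sigma|\ge1$ and $|q|$ is bounded away from zero, $P$ has no critical point in the region. Its level sets thus form a smooth family of closed hypersurfaces. When $\psi=0$ they bound the convex bodies $\{\varphi\le R\}$, so all of them are spheres.

\emph{Step 2: an exact isotropic lift.} Put $\theta(x)=\Pi f\in M_\R$ and
\[ S'=\{x+i\theta(x):P(x)=R\}\subset Y. \]
For $\xi\in M_\R$ we have $\sum\theta_a\,dp_a(\xi)=(\Pi f,\xi)=(f,\xi)$. Hence, on $S'$,
\[ \lambda=d\Big(\sum_a p_a\theta_a\Big)-\psi\,d\varphi+\alpha\,d\varphi_+-\beta\,d\varphi_- . \]
On $S'$ we also have $\varphi=R/b(t,\psi)$, so $\alpha$, $\beta$ and $\varphi_\pm$ are functions of $t$ alone. The last two terms are therefore pulled back from an interval, and $\lambda|_{S'}$ is exact.

\emph{Step 3: the lift is $C^1$-close to a fiber.} Put
\[ u(x)=W(x+i\theta(x))-e^{i\psi}P(x)=\sum_a p_a\big(e^{i\theta_a}-e^{if_a}\big). \]
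We claim that
\begin{equation}\label{eq:error}
u=o(\varphi),\qquad |du|=o(\sqrt\varphi).
\end{equation}
Let $\epsilon=f-\theta$. Then $\|\epsilon\|=o(\sqrt\varphi)$ by \eqref{eq:proj}, and $|u|\le\sqrt\varphi\,\|\epsilon\|$ gives the first estimate.

For the second, let a dot denote the derivative along $\xi\in M_\R$, where $\|\xi\|=1$. We have $\dot p_a=p_a\xi_a$ and $|\dot t|\le2\varphi^{-1/2}$. So $|\dot f|_\infty=O(\varphi^{-1/2})$, and $\deg\dot f=0$. Differentiating the condition that $\theta-f$ is orthogonal to $M_\R$ gives $\dot\theta=\Pi(\dot f+\epsilon\xi)$, where $\epsilon\xi$ is the componentwise product. With $v=(e^{-i\theta_a})_{a\in A}$ we obtain
\[ \dot u=\sum_a p_a\big(e^{i\theta_a}-e^{if_a}\big)(\xi_a+i\dot f_a)+i(\Pi\dot f-\dot f,\,v)+i(\epsilon\xi,\,\Pi v). \]
The three terms are bounded respectively by
\[ \|\epsilon\|(1+\|\dot f\|),\qquad \sqrt\varphi\,\|\Pi\dot f-\dot f\|,\qquad \|\epsilon\|\,|\Pi v|_\infty . \]
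Each is $o(\sqrt\varphi)$, by \eqref{eq:proj} and Lemma~\ref{lem:proj}(i). This proves \eqref{eq:error}.

\emph{Step 4: transport into the fiber.} Regard $u$ as a function on $Y$ which is independent of $\theta$, and put $W_\kappa=W-\kappa u$ for $0\le\kappa\le1$. Then $W_1=Re^{i\psi}$ on $S'$. Let $W^\nu=\sum\nu_aw_a$. On $S'$ we have $W^\nu=e^{i\psi}q\varphi+o(\varphi)$, so $|W^\nu|\ge2c_0\varphi$ there for a constant $c_0>0$.

Let $U$ be the part of our region where $|W^\nu|>c_0\varphi$. By \eqref{eq:proj} we have $dW(\Pi\nu)=W^\nu+o(\varphi)$, and $\|\Pi\nu\|\le\eta_+\sqrt\varphi$. So $|dW|$ is comparable to $\sqrt\varphi$ on $U$. Since $dW$ is complex linear, \eqref{eq:error} shows that each $W_\kappa$ is a submersion on $U$ with symplectic fibers. It also shows that the vector field $\zeta_\kappa$ which is symplectically orthogonal to these fibers and satisfies $dW_\kappa(\zeta_\kappa)=u$ has length $o(\sqrt\varphi)$.

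The differentials of $\varphi$ and $W^\nu$ have norm $O(\sqrt\varphi)$. Flowing along $\zeta_\kappa$ from $\kappa=1$ to $\kappa=0$ therefore changes both functions by $o(\varphi)$, and $S'$ stays in $U$. The value of $W_\kappa$ is constant along the flow, so $S'$ is carried to a sphere $S(R,\psi)\subset U\cap W^{-1}(Re^{i\psi})$. This sphere is exact Lagrangian in the fiber, because the Lie derivative of $\lambda$ along $\zeta_\kappa$ restricts to $d(\lambda(\zeta_\kappa))$ on the fibers of $W_\kappa$. Finally, for $\psi=0$ we have $f=0$ and $u=0$, so $S(R,0)$ is the positive sphere.
\end{proof}

Step 4 also carries the family to the fibers of any sufficiently small holomorphic perturbation of $W$.

\begin{eg}
Take $A=\{-1,2,3\}\subset\Z$ and $W=z^{-1}+z^2+e^{-\tau}z^3$. The second circuit has $\eta_+=3$, $\eta_-=2$ and $d=1$. After rescaling by $z=e^\tau u$, it is governed by $u^2+u^3$, which has the critical value $4/27$ at $u=-2/3$. The sphere consists of two points, one of which is the root of $u^2+u^3=w$ that is positive for $w>0$. This root continues over $|\arg w|<2\pi$. When $w$ passes through $4/27$ with argument $0$, it is the other two roots that collide. Our root arrives at $-2/3$ only when $\arg w=\pm2\pi$.
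\end{eg}

\section{Mirror symmetry for the minimal model program}\label{sec:hms}

We now describe the two decompositions, keeping track of the integer on which each step depends. Theorem~\ref{thm:spheres} becomes a window rule for thimbles, and the comparison is then formal. Throughout, $\tau$ is sufficiently large.

\subsection{Clusters of thimbles}

Choose numbers $\mu_j\in(s_j,s_{j+1})$, and put
\[ R_j=e^{\tau\mu_j},\qquad V_j=\{|W|\le R_j,\ \varphi\le4R_j\}\subset Y. \]
By Lemma~\ref{lem:crit}, $V_j$ contains exactly the critical points belonging to the first $j$ circuits. By Corollary~\ref{cor:est}, the fibers of $W$ in $V_j$ are transverse to $\{\varphi=4R_j\}$.

If $W$ has degenerate critical points or repeated critical values, we replace it by a generic holomorphic perturbation without changing the notation. The perturbation is chosen after $\tau$ and is as small as we like on $V_r$, so all our estimates survive. Non-generic functions have complex codimension at least one, so they can also be avoided along a path of phases $\delta$. Thus $W|_{V_j}$ is a Stein Lefschetz fibration in the sense of \cite{GP}.

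Let $\cF_j$ be its Fukaya-Seidel category with base point $R_j$, and put $\cF_0=0$. This is the derived category of the directed $A_\infty$-category of a distinguished basis of vanishing cycles, with the standard grading of the torus. We use the following facts from \cite[Sections 16--18]{Sei}. Each vanishing path defines an exceptional object, its thimble, up to shift. A distinguished basis gives a full exceptional collection, whose forward morphisms are the Floer cohomologies of the vanishing cycles. Paths arriving at $R_j$ from below precede those arriving from above. Hurwitz moves act by mutations.

The Floer theory of compact exact Lagrangians does not change when a Liouville domain is enlarged or deformed. Hence $\cF_r$ is the Fukaya-Seidel category of $W$ on all of $Y$, which is the category considered in \cite{DKK}. For the same reason, a path from $R_{j-1}$ to $R_j$ through the regular values in the annulus between them defines a fully faithful functor $\cF_{j-1}\to\cF_j$. It acts on thimbles by concatenating paths.

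Fix $j$. We measure arguments in the universal cover of the annulus, starting from $0$ at the base points. The $m$-th \emph{cluster} is the set of critical values in the disc of radius $\rho/10d$ about $\rho e^{i\psi_m}$. Consider the vanishing paths that stay in this disc until they leave it radially outwards, and that turn back from the argument $\psi_m$ to $0$ only beyond the radius $2\rho$. Let $\cC_m\subset\cF_j$ be generated by their thimbles.

For $j\ge2$, let $\gamma_m$ be a path of increasing modulus from $R_{j-1}$ to $R_j$ which crosses the circle of clusters radially at the argument $\psi_m+\pi/d$. Let $\iota_m:\cF_{j-1}\to\cF_j$ be its functor and $\cA_m$ its image. For $j=1$ put $\cA_m=0$. Reading off distinguished bases gives
\begin{equation}\label{eq:Asod}
\cF_j=\langle\cA_m,\cC_{m+1},\dots,\cC_{m+d}\rangle,\qquad \langle\cA_{m-1},\cC_m\rangle=\langle\cC_m,\cA_m\rangle .
\end{equation}
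For each thimble $\Delta$ of $\cF_{j-1}$, the object $\iota_m\Delta$ is the mutation of $\iota_{m-1}\Delta$ through $\cC_m$, up to shift.

Moving $\delta$ along a path identifies the categories $\cF_j$ at its ends and takes thimbles to thimbles. The clusters and the paths $\gamma_m$ move continuously. So this transport preserves each $\cC_m$ and commutes with each $\iota_m$ on thimbles.

\begin{defn}
Let $k\in\Z^A$. At the phase $-2\pi k$ the coefficients of $W$ are positive, and we have the positive thimble. Its path is perturbed slightly if it meets other critical values. Let $T^j_k\in\cF_j$ be its transport to the phase $\delta$, along a path of phases which is the same for all $j$.
\end{defn}

\begin{prop}\label{prop:rule}
Let $j\ge2$. If $m<\deg k\le m+\eta_-$, then $\iota_mT^{j-1}_k\cong T^j_k$ up to shift.
\end{prop}

\begin{proof}
The statement is invariant under transport, so we may take $\delta=-2\pi k$. Then $\gamma_m$ crosses the circle at the argument
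\[ \frac{\pi}{d}\big(\eta_-+1+2(m-\deg k)\big), \]
whose absolute value is at most $\pi(\eta_--1)/d$. Apply Theorem~\ref{thm:spheres} with $\psi_*=\pi(\eta_--\frac12)/d$.

Consider the paths from $R_{j-1}$ to $R_j$ which follow the real axis outside $\rho/2\le|w|\le2\rho$, and which inside this annulus are graphs $\psi=\psi(R)$ with $|\psi|\le\psi_*$. Such a path extends the vanishing path of $T_k^{j-1}$, provided that it misses the critical values. A small perturbation of the real segment gives $T^j_k$, and another path of this kind gives $\iota_mT^{j-1}_k$. Join these two paths by a generic isotopy of graphs, which crosses one critical value at a time.

For every path of the isotopy that misses the critical values, the vanishing cycle over $(R,\psi(R))$ is exact isotopic to $S(R,\psi(R))$. Indeed this is true at $R=\rho/2$, and the spheres form a smooth family of exact Lagrangians along the path.

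When the path crosses a critical value $w_0$, its thimble is mutated through the thimble of a path from $w_0$ that runs alongside it. The morphisms between the two may be computed in a fiber close to $w_0$. There the second vanishing cycle is a small sphere near the critical point, while the compact family $S(R,\psi)$ stays away from that point. The two cycles are disjoint, so the mutation does not change the object.
\end{proof}

\subsection{Windows}

Let $G$ be the kernel of $(\C^*)^A\to N\otimes\C^*$. For $s\in\R$ put
\[ U_s=\big\{z\in\C^A:\{a:z_a=0\}\subset A(y)\text{ for some $y$ with }\ell(y)=s\big\}. \]
For $s_j<s<s_{j+1}$ the quotient $X_j=[U_s/G]$ does not depend on $s$. It is the smooth projective toric stack whose fan is normal to the polytope $\{\ell\le s\}$, with ray generators taken from $A$. We put $X_0=\emptyset$. Each $k\in\Z^A$ defines a line bundle $\cO(k)=\cO(\sum k_aD_a)$ on each of these quotients, where $D_a=\{z_a=0\}$.

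The polytope $\{\ell\le s\}$ belongs to the divisor $\sum h_aD_a-sK$. So decreasing $s$ runs the minimal model program with scaling, and $X_r,\dots,X_1$ are the birational models in the mirror sequence of \cite{DKK}. Any $X$ as in Theorem~\ref{thm:intro} occurs among them. To see this, take $A$ to be its set of ray generators and $h$ to be the ample class, and put $s=0$.

Fix $j$, and write $X_+=X_j$, $X_-=X_{j-1}$ and $\mathfrak X=[U_{s_j}/G]$. By the usual description of a wall crossing \cite[Chapter 15]{CLS}, $X_\pm$ is the complement in $\mathfrak X$ of the locus where $z_a=0$ for all $a\in C^\pm$. Let
\[ E=\{z_a=0\text{ for all }a\in C^-\}\subset X_+ . \]
This is a bundle of weighted projective spaces with weights $(c_a)_{a\in C^+}$. Its base is the center $B_j$, a toric stack which may have a generic stabilizer. For $j=1$ it is the Mori fiber space $X_1\to B_1$.

For an interval $I$ of integers, let $\cG_I\subset D^b(\mathfrak X)$ be the thick subcategory generated by the $\cO(k)$ with $\deg k\in I$. In $D^b(X_+)$, define the thick subcategories
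\[ \cD_m=\langle\cO(k):m<\deg k\le m+\eta_-\rangle,\qquad \cB_m=\langle\cO_E(k):\deg k=m\rangle . \]

\begin{thm}[\cite{Kaw,BFK,HL}]\label{thm:windows}
The restriction $\cG_I\to D^b(X_\pm)$ is fully faithful if $|I|\le\eta_\pm$, and it is an equivalence if $|I|=\eta_\pm$. Each $\cB_m$ is equivalent to $D^b(B_j)$, and
\begin{equation}\label{eq:Bsod}
D^b(X_+)=\langle\cD_m,\cB_{m+1},\dots,\cB_{m+d}\rangle,\qquad \langle\cD_{m-1},\cB_m\rangle=\langle\cB_m,\cD_m\rangle .
\end{equation}
The last category is the image of $\cG_{[m,m+\eta_-]}$.
\end{thm}

The interval $[m+1,m+\eta_-]$ thus gives the \emph{window embedding}
\[ \Psi_m:D^b(X_-)\to D^b(X_+), \]
whose image is $\cD_m$.

Since the indices matter here, we recall where they come from. If $\deg k=m$, the Koszul complex of $(z_a)_{a\in C^-}$ resolves $\cO_E(k)$ by line bundles with degrees from $m$ to $m+\eta_-$, and it is acyclic on $X_-$. The determinant of the normal bundle of $E$ has degree $-\eta_-$. Lastly, $\cO_E(k)$ has no cohomology when $-\eta_+<\deg k<0$.

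\subsection{Comparison of the decompositions}

\begin{defn}
An equivalence $\Phi_j:\cF_j\to D^b(X_j)$ is \emph{normalized} if $\Phi_j(T^j_k)\cong\cO(k)$ up to shift for every $k\in\Z^A$.
\end{defn}

The following form of toric mirror symmetry is proved in Appendix~\ref{app:hms}.

\begin{prop}\label{prop:hms}
Normalized equivalences exist for every $j$ and every $\delta$.
\end{prop}

Our main theorem says that every such equivalence respects the minimal model program.

\begin{thm}\label{thm:main}
Let $\Phi_j:\cF_j\to D^b(X_j)$ be a normalized equivalence. Then
\[ \Phi_j(\cA_m)=\cD_m\qquad\text{and}\qquad\Phi_j(\cC_m)=\cB_m \]
for every $m\in\Z$. If $j\ge2$, then for every $m$ there is a normalized equivalence $\Phi_{j-1}:\cF_{j-1}\to D^b(X_{j-1})$ with $\Phi_j\circ\iota_m\cong\Psi_m\circ\Phi_{j-1}$.
\end{thm}

\begin{proof}
Suppose first that $j=1$, so that $\cA_m$ and $\cD_m$ are zero. At the phase $-2\pi k$ we have $\psi_{\deg k}=0$, and the positive thimble lies in $\cC_{\deg k}$. Hence $T^1_k\in\cC_{\deg k}$, which gives $\cB_m\subset\Phi_1(\cC_m)$ for all $m$. Two semi-orthogonal decompositions of one category coincide if one is termwise contained in the other. So \eqref{eq:Asod} and \eqref{eq:Bsod} give equality.

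Now let $j\ge2$. By Theorem~\ref{thm:windows}, the $\cO(k)$ with $m<\deg k\le m+\eta_-$ generate $D^b(X_{j-1})$. By Proposition~\ref{prop:hms} for $j-1$, the corresponding $T^{j-1}_k$ generate $\cF_{j-1}$. Proposition~\ref{prop:rule} then shows that the corresponding $T^j_k$ generate $\cA_m$. Therefore $\Phi_j(\cA_m)=\cD_m$.

The Koszul complex places $\cB_m$ in the category generated by $\cD_{m-1}$ and $\cD_m$. By \eqref{eq:Asod}, that category is contained in $\langle\Phi_j(\cC_m),\cD_m\rangle$. There are no morphisms from $\cD_m$ to $\cB_m$, so $\cB_m\subset\Phi_j(\cC_m)$. Comparing \eqref{eq:Asod} with \eqref{eq:Bsod} again gives equality.

It follows that $\Phi^{(m)}=\Psi_m^{-1}\Phi_j\iota_m$ is an equivalence from $\cF_{j-1}$ to $D^b(X_{j-1})$. It remains to show that it is normalized. Consider the functor
\[ \langle\cB_m,\cD_m\rangle\cong\cG_{[m,m+\eta_-]}\longrightarrow D^b(X_-). \]
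It inverts both $\Psi_{m-1}$ and $\Psi_m$. It annihilates $\cB_m$, since the Koszul complex is acyclic on $X_-$. For a thimble $\Delta$, the objects $\Phi_j\iota_{m-1}\Delta$ and $\Phi_j\iota_m\Delta$ differ by a mutation through $\Phi_j(\cC_m)=\cB_m$. Thus $\Phi^{(m)}(\Delta)$ is independent of $m$, up to shift. For $\Delta=T^{j-1}_k$ we may choose $m=\deg k-1$, and then Proposition~\ref{prop:rule} shows that this object is $\cO(k)$.
\end{proof}

To iterate, fix $j$ and choose integers $m_1,\dots,m_j$, one for each circuit. Let $d_i$ be the value of $d$ for the $i$-th circuit. For $1\le l\le d_i$, let $\cT_{i,l}\subset\cF_j$ be the image of $\cC_{m_i+l}\subset\cF_i$ under $\iota_{m_j}\circ\cdots\circ\iota_{m_{i+1}}$. Likewise, let $\cS_{i,l}\subset D^b(X_j)$ be the image of $\cB_{m_i+l}\subset D^b(X_i)$ under $\Psi_{m_j}\circ\cdots\circ\Psi_{m_{i+1}}$. With $\cT_i=\langle\cT_{i,1},\dots,\cT_{i,d_i}\rangle$ and $\cS_i=\langle\cS_{i,1},\dots,\cS_{i,d_i}\rangle$ we have
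\[ \cF_j=\langle\cT_1,\dots,\cT_j\rangle,\qquad D^b(X_j)=\langle\cS_1,\dots,\cS_j\rangle . \]

These are the decompositions in the conjectures. In a radar screen of \cite{DKK}, the paths to the smaller circles cross the $i$-th annulus side by side, and so along some $\gamma_{m_i}$. The paths to the $i$-th circle lie in the complement of this slit, and their thimbles generate $\cT_i$. On the other side, $m_i$ is the choice of window at the $i$-th step. The conjectures leave the matching of these choices implicit, and the corollary covers all of them.

\begin{cor}\label{cor:conj}
A normalized equivalence $\cF_j\to D^b(X_j)$ takes $\cT_{i,l}$ onto $\cS_{i,l}$, for all $i$ and $l$ and for every choice of $m_1,\dots,m_j$. In particular, \cite[Conjecture 3.22]{DKK} and \cite[Conjecture 1]{BDFKK} hold.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to the circuits $j,j-1,\dots,1$ in turn. The first conjecture is the case $j=r$. The second allows any $j$ and concerns the finer decomposition into clusters.
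\end{proof}

\begin{eg}
Let $A=\{(\pm1,0),(0,\pm1),(-1,-1)\}$, and take the degeneration of \cite[Example 3.10]{DKK}. Then $X_3$ is the blow-up of $X_1=\PP^2$ at two points, and $(d_1,d_2,d_3)=(3,1,1)$. For $m_1=m_2=m_3=-1$ the window embeddings are pullbacks. The five thimbles are therefore mirror to
\[ \cO,\quad\cO(H),\quad\cO(2H),\quad\cO_{E_1},\quad\cO_{E_2}, \]
where $H$ is the class of a line and $E_1,E_2$ are the exceptional curves.
\end{eg}

We close by noting that the sector in Theorem~\ref{thm:spheres} is the largest possible, for every circuit with $\eta_->0$. Take $\delta=0$, and suppose that the spheres extended over the cluster at $\psi_0=\pi\eta_-/d$. The proof of Proposition~\ref{prop:rule} would give $T^j_0\in\cA_0$, and hence $\cO\in\cD_0$. This contradicts \eqref{eq:Bsod}, since $\cO\to\cO_E$ is a nonzero morphism to an object of $\cB_0$.

\appendix

\section{Tropical estimates}\label{app:est}

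This appendix collects the estimates used above. All of them come from the fact that only the monomials in a single set $A(y)$ matter at any given point.

\begin{lem}\label{lem:dom}
For every $x\in M_\R$ there is a $y\in M_\R$ with $\sum_{a\notin A(y)}p_a=o(\varphi)$. Given $\mu\in\R$, in a region where $\varphi$ is comparable to $e^{\tau\mu}$ one may take $\ell(y)=\mu$.
\end{lem}

\begin{proof}
For a nonempty set $I\subset A$, put $e_I(y)=\max_{a\in I}(\ell(y)-y_a+h_a)$. This function vanishes exactly when $I\subset A(y)$. Both $e_I$ and $e_I+|\ell-\mu|$ are nonnegative and piecewise affine with finitely many pieces, so they attain their infima. Choose $\kappa>0$ such that $2\kappa$ is smaller than all of the nonzero infima.

Given $x$, let $I$ be the largest set with $e_I(x/\tau)\le\kappa$. Then $p_a\le e^{-\kappa\tau}\varphi$ for $a\notin I$, and $e_I$ has a zero. In the region of the second statement we have $\ell(x/\tau)=\mu+o(1)$, so $e_I+|\ell-\mu|$ also has a zero.
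\end{proof}

\begin{lem}\label{lem:proj}
The projection $\Pi$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $|\Pi f|_\infty=O(|f|_\infty)$.
\item In a region where $\varphi$ is comparable to $e^{\tau\mu}$, we have $\|f-\Pi f\|=o(\sqrt\varphi)|f|_\infty$ for all $f$ if $\mu$ is not a level. If $\mu=s_j$, the same holds for all $f$ with $\deg f=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a basis $I\subset A$ of $N_\R$, let $f^I\in M_\C$ agree with $f$ on $I$. By Cramer's rule and the Cauchy-Binet formula, $\Pi f$ is the convex combination of the $f^I$ with weights proportional to $\det(I)^2\prod_{a\in I}p_a$. This is Jacobi's formula for least squares, and it gives (i).

For (ii), take $y$ from Lemma~\ref{lem:dom} with $\ell(y)=\mu$. By hypothesis $f$ satisfies every linear relation among the elements of $A(y)$. So it agrees on $A(y)$ with some $\xi\in M_\C$ such that $|\xi|_\infty=O(|f|_\infty)$. Then $\|f-\Pi f\|^2\le\|f-\xi\|^2=o(\varphi)|f|^2_\infty$.
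\end{proof}

The map $x\mapsto p=\sum p_aa$ is a diffeomorphism from $M_\R$ to $N_\R$. It identifies $(Y,\lambda)$ with $(T^*\TT,\,p\,d\theta)$. Let $Z=p\,\partial_p$ be the Liouville field. Our convention for Hamiltonian fields is $X_H=\partial_pH\,\partial_\theta-\partial_\theta H\,\partial_p$.

\begin{cor}\label{cor:est}
Suppose that $\mu$ is not a level. In a region where $\varphi$ is comparable to $e^{\tau\mu}$, the identities
\[ Z\varphi=\varphi,\qquad ZW=W,\qquad X_{\Im W}W=-\varphi,\qquad X_{\Im W}\varphi=-\Re W \]
hold up to $o(\varphi)$. The horizontal lift $\tilde\zeta$ of $\zeta\in\C$ satisfies $|d\varphi(\tilde\zeta)|\le(1+o(1))|\zeta|$. Where $\varphi\ge2|W|$, the restriction of $\varphi$ to a fiber of $W$ has no critical point.
\end{cor}

\begin{proof}
Let $\mathbf 1=(1,\dots,1)$ and $v=(\bar w_a/p_a)_{a\in A}$. For $\xi\in M_\C$ we have $d\varphi(\xi)=\Re(\xi,\mathbf 1)$ and $dW(\xi)=(\xi,v)$. Moreover $Z=\Pi\mathbf 1$ and $X_{\Im W}=-\Pi v$. Lemma~\ref{lem:proj}(ii) now gives the four identities, as well as $|dW|^2=\|\Pi v\|^2=\varphi+o(\varphi)$. Since $|d\varphi|^2\le\varphi$, the bound on lifts follows. Finally, $Z-\widetilde{ZW}$ is tangent to the fibers, and the derivative of $\varphi$ along it is at least $\varphi-|W|-o(\varphi)$.
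\end{proof}

\section{Thimbles and line bundles}\label{app:hms}

Here we prove Proposition~\ref{prop:hms}. The Lagrangian sections below are those of \cite{Ab,Han,HH}, and the comparison of a fiber with a skeleton is a version of the results of \cite{GS,Z1}. We include a proof because we need the statement for stacks that are not nef Fano, and for the thimbles of the holomorphic function $W$ itself.

\subsection{Wrapped categories}

Fix $j$. Write $R$, $V$ and $X$ for $R_j$, $V_j$ and $X_j$, and let $\Sigma$ be the fan of $X$. Every $p\in N_\R$ has a unique expression $p=\sum\bar p_aa$ with coefficients $\bar p_a\ge0$ supported on the generators of a cone of $\Sigma$. For a closed subset $\ff$ of the contact boundary of $T^*\TT$, let $\cW(\ff)$ be the split-closed derived category of the partially wrapped Fukaya category stopped at $\ff$. We use three groups of known results.

\begin{enumerate}[label=(W\arabic*),leftmargin=*]
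\item \emph{Stops} \cite[Sections 1 and 3]{GPS1}. An inclusion $\ff'\subset\ff$ gives a functor $\cW(\ff)\to\cW(\ff')$, and decreasing intersections go to colimits. Shrinking a stop into itself by a contact flow gives an equivalence. Consequently, the functor is an equivalence if the forward flow of a contact vector field maps both $\ff$ and $\ff'$ into themselves and $\ff'$ contains the attractor of $\ff$.

The categories of a family of Liouville pairs are locally constant, and so is the object defined by a continuous family of Lagrangians avoiding the stops. A positive isotopy from $L$ to $L'$ gives a continuation map $L'\to L$, compatible with the functors above. It is invertible if the isotopy avoids the stop. Its cone is a linking disc if the isotopy crosses a Legendrian stop once, transversely.

\item \emph{Lefschetz fibrations} (\cite[Section 6]{GP}, \cite[Corollary 1.17 and Section 8.6]{GPS1}). Consider a Stein Lefschetz fibration over a disc. Add a large multiple of the radial Liouville form of the base, and round the corners. The resulting Liouville domain, with a fiber $F$ in its boundary, is obtained up to deformation from $F\times D^2$ by attaching Weinstein handles along the vanishing cycles. Its wrapped category stopped at $F$ is equivalent to the Fukaya-Seidel category, and thimbles correspond to thimbles. The boundary of a thimble is made Legendrian by an exact change of the Liouville form, which is not needed if the form vanishes on it.

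\item \emph{Skeleta} (\cite[Theorem 1.1]{GPS2}, \cite{FLTZ,Kuw}). Let $\Lambda$ be the boundary at infinity of
\[ \{(\theta,p):\theta_a\in2\pi\Z\text{ whenever }\bar p_a>0\}. \]
For a cone $\sigma\in\Sigma$, let $\Lambda_\sigma$ be the part of $\Lambda$ with $p\in\sigma$, and let $X_\sigma\subset X$ be the corresponding chart. There are equivalences $\Theta:\cW(\Lambda)\to D^b(X)$ and $\cW(\Lambda_\sigma)\to D^b(X_\sigma)$ which take stop removal to restriction. Up to shift, cotangent fibers avoiding the stop go to line bundles. When $\sigma$ is the ray through $a$, linking discs go to line bundles on $D_a\cap X_\sigma$, again up to shift.
\end{enumerate}

In (W3), the conventions on signs and opposite categories can be absorbed by inversion on $\TT$ and by duality on $X$.

\subsection{Proof of Proposition~\ref{prop:hms}}

\emph{Step 1: the total space is $T^*\TT$.} Let $\lambda_\C$ be the radial Liouville form on $\C$, whose Liouville field is $w/2$. For $K\ge0$, let $Z_K$ be the Liouville field of $\lambda_K=\lambda+KW^*\lambda_\C$. Adding $KW^*\lambda_\C$ changes neither the form on the fibers nor the horizontal spaces. So near $\partial V$ the difference $Z_K-Z$ is the horizontal lift of $t(W/2-ZW)$, for a function $t$ with values in $[0,1]$. Corollary~\ref{cor:est} gives
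\[ Z_K\varphi\ge\varphi/2-o(\varphi),\qquad Z_KW=(1-t/2)W+o(\varphi). \]
Thus $Z_K$ points out of both faces of $V$, for every $K\ge0$.

Let $\mathfrak n$ be a smoothing of $\max(|W|,\varphi/4)$ near the corner which is homogeneous of degree one and nondecreasing in $|W|$ and $\varphi$. Put
\[ Q=\{\mathfrak n=R\},\qquad F=\{W=-R,\ \varphi\le2R\}\subset Q. \]
By Corollary~\ref{cor:est}, $F$ differs from the fiber of $V$ over $-R$ by a collar. The forms $\lambda_K$ make $(\{\mathfrak n\le R\},F)$ a family of Liouville pairs, parametrized by $K$ and $\delta$. For $K=0$ the completion is $T^*\TT$, and $Q$ is identified with its contact boundary. By (W1) and (W2) we obtain $\cF_j\cong\cW(F)$, compatibly with transport in $\delta$. When $\delta\in2\pi\Z^A$, every $\lambda_K$ vanishes on the positive thimble. So this thimble goes to the cotangent fiber $\{\theta=0\}$.

\emph{Step 2: thickening the stop.} Let $\chi_\tau=\Re W/\varphi$, regarded as a function on $Q$, and put $\ff_\tau(t)=\{\chi_\tau\le t\}$. For $g=W$ or $g=\varphi$, let $\hat g$ be the extension of $g|_Q$ that is homogeneous of degree one in $p$. Along $Q$,
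\[ d\hat g-dg=\frac{g-Zg}{Z\mathfrak n}\,d\mathfrak n \]
has norm $o(\sqrt R)$. The identities of Corollary~\ref{cor:est} therefore also hold for $\hat W$ and $\hat\varphi$. The Hamiltonian field of $\Im\hat W$ descends to a contact vector field $\Xi$ on $Q$, and
\[ \Xi\chi_\tau=-(1-\chi_\tau^2)+o(1). \]
So for each $\varepsilon>0$ and all large $\tau$, (W1) shows that the inclusions among the stops $\ff_\tau(t)$ with $|t|\le1-\varepsilon$ induce equivalences.

The attractor of $\ff_\tau(0)$ lies in $\ff_\tau(-3/4)$. There $\hat\varphi$ grows exponentially under the flow, while $\Im\hat W$ is conserved. As the attractor is compact and invariant, $\Im\hat W/\hat\varphi$ must vanish on it. Hence it lies in $F=\{\Im\hat W=0,\ \chi_\tau\le-1/2\}$. This set is forward invariant, so $\cW(\ff_\tau(0))\to\cW(F)$ is an equivalence.

\emph{Step 3: passing to the skeleton.} The functions $\bar p_a$ are Lipschitz, so Lemma~\ref{lem:dom} gives $p_a=\bar p_a+o(\varphi)$ on $Q$. As functions on the contact boundary of $T^*\TT$, the $\chi_\tau$ thus converge uniformly to
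\[ \chi_\infty=\frac{\sum\bar p_a\cos(\theta_a+\delta_a)}{\sum\bar p_a}. \]
Take $\delta=(\pi,\dots,\pi)$, so that $\{\chi_\infty=-1\}=\Lambda$. For $\tau$ large and all $\tau'\ge\tau$ we have
\[ \ff_\tau(0)\supset\ff_{\tau'}(-0.1)\supset\ff_\tau(-0.2)\supset\ff_{\tau'}(-0.3). \]
By Step 2, the composite of any two consecutive functors in this chain is an equivalence. So all three are equivalences.

Now let $\tau_i$ tend to infinity so quickly that $|\chi_{\tau_i}-\chi_\infty|\le2^{-i-3}$ and Step 2 applies to $\tau_i$ with $\varepsilon=2^{-i}$. The stops $\ff_{\tau_i}(-1+2^{-i})$, for $i\ge1$, decrease to $\Lambda$. We have just seen that $\cW(\ff_\tau(0))$ maps to each of their categories by an equivalence. Passing to the colimit gives
\[ \cW(F)\xleftarrow{\ \sim\ }\cW(\ff_\tau(0))\xrightarrow{\ \sim\ }\cW(\Lambda). \]
For an arbitrary $\delta$, we first transport to $(\pi,\dots,\pi)$ along a fixed path. Composing with $\Theta$ then gives an equivalence $\cF_j\to D^b(X)$.

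\emph{Step 4: the thimbles are sections.} Let $k\in\Z^A$. Consider smooth functions $H$ on $N_\R$ which, outside a compact set, are homogeneous of degree one and satisfy
\begin{equation}\label{eq:adm}
|\langle a,dH(p)\rangle+\delta_a+2\pi k_a|<\frac\pi4\qquad\text{whenever}\quad\bar p_a\ge\frac1{10|A|}\sum_{a'}\bar p_{a'} .
\end{equation}
They form a convex set. To see that it is not empty, average the piecewise linear function $-\sum(\delta_a+2\pi k_a)\bar p_a$ over a small neighborhood of the identity in $GL(N_\R)$, and smooth the result near the origin.

Let $L_k$ be the section $\theta=dH(p)$. On its boundary at infinity we have $\chi_\infty>1/2$, so it avoids $\ff_\tau(0)$ and $F$. It can be chosen continuously along any path of phases. At $\delta=-2\pi k$ we may take $H=0$, and then $L_k$ is the positive thimble. By (W1) and Step 1, $T^j_k$ corresponds to $L_k$, up to shift, for every $\delta$.

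\emph{Step 5: the sections are line bundles.} Take $\delta=(\pi,\dots,\pi)$ again, and let $\sigma\in\Sigma$. Any section satisfying \eqref{eq:adm} for $p\in\sigma$ avoids $\Lambda_\sigma$, as one sees from the largest of the $\bar p_a$. The generators of $\sigma$ are linearly independent, so some linear function satisfies this condition. By convexity, $L_k$ is isotopic to a cotangent fiber in the complement of $\Lambda_\sigma$. By (W3), $\Theta(L_k)$ is a shifted line bundle on every chart, and hence on $X$.

Let $a\in A$ be a ray generator of $\Sigma$, and let $e_a\in\Z^A$ be the corresponding basis vector. Choose functions $H_k$ and $H_{k+e_a}$ by the same averaging, and add a small multiple of a norm to the first. Then $H_k>H_{k+e_a}$ at infinity. Linear interpolation is a positive isotopy from $L_{k+e_a}$ to $L_k$, and it gives a map $\Theta(L_k)\to\Theta(L_{k+e_a})$.

The isotopy avoids $\Lambda_\sigma$ when $a\notin\sigma$, so the map is invertible off $D_a$. When $\sigma$ is the ray through $a$, the isotopy crosses $\Lambda_\sigma$ once, transversely. By (W1) and (W3), the map therefore vanishes to order one along $D_a$. Hence
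\[ \Theta(L_{k+e_a})\cong\Theta(L_k)\otimes\cO(D_a). \]
If $a$ is not a ray generator of $\Sigma$, then neither $L_k$ nor $\cO(k)$ depends on $k_a$. So $\Theta(L_k)\cong\Theta(L_0)\otimes\cO(k)$ for all $k$. Tensoring with the inverse of $\Theta(L_0)$ gives a normalized equivalence. \qed

\end{document}
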